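# Stable traveling autosolitons in two-component reaction-diffusion systems with sharp interfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** The dispersion relation of Muratov and Osipov is extended from static to traveling planar patterns, and it is proved to determine stability in the full reaction-diffusion system. For slow, nearly radial patterns it reduces to two universal scalar equations. Stability then depends on one number, the logarithmic derivative of the perimeter with respect to the area. Discs fail the resulting criterion and thin rings satisfy it. Consequently every N-system, including the cubic FitzHugh-Nagumo model, has exponentially stable localized traveling waves in the plane, without a third component or global feedback.

## I. Introduction

Many chemical, biological and electronic media support localized patterns called autosolitons (AS) [1]. The basic model of such a medium couples an activator $\theta$ to an inhibitor $\eta$:
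$$
\alpha\,\theta_t=\epsilon^2\Delta\theta-q(\theta,\eta,A),\qquad \eta_t=\Delta\eta-Q(\theta,\eta,A).\tag{1}
$$
Here $\epsilon$ and $\alpha$ are ratios of length and time scales, and $A$ is a control parameter. One speaks of an N-system when the nullcline $q=0$ is N-shaped. For small $\epsilon$ its patterns consist of hot and cold domains with thin walls.

Extending work on a piecewise-linear model [2], Muratov and Osipov [3] formally derived a dispersion relation for static patterns in any N-system. Their thresholds involve the nonlinearities only through three constants $B$, $C$, $Z$. They found that a disc-shaped AS starts to pulsate before it starts to move, unless $\epsilon$ is extremely small. Their theory does not say whether a moving AS is stable. The rigorous results of Refs. [4–6] also concern static layers.

Stable traveling spots were obtained by adding a global feedback [7] or a second inhibitor [8]. Van Heijster and Sandstede found supercritical drift bifurcations in a three-component FitzHugh-Nagumo system, and remarked that this does not seem possible with two components [9]; see also Ref. [10]. Pismen argued, from a formal expansion of a boundary integral, that two components can suffice [11]. Traveling spots have been constructed for an interface problem without inhibitor diffusion [12]. Stable moving patterns have been seen numerically in the Gray-Scott model [13], which is not an N-system. We know of no proof that a two-component FitzHugh-Nagumo system has a stable localized traveling wave in the plane.

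In this paper we prove that every N-system has one. The wave is a ring, and its limiting shape and speed are universal.

Several ingredients are known. Static rings were studied in Refs. [14,15]. The interface law is standard [2,16,17], and Ref. [16] observed that a large logarithm nearly fixes the area of a planar domain. Our existence proof is an infinite-dimensional reduction of the type used in Ref. [18]. Testing with derivatives of the solution follows Ref. [19].

Section II states the main theorem and constructs traveling solutions of Eq. (1) from traveling interfaces. Section III justifies their dispersion relation. Section IV solves it for slow patterns, and Sec. V treats discs and rings. Section VI discusses the outcome.

## II. Asymptotic solutions for traveling patterns

### A. The systems and the main result

Let $q,Q$ be smooth. We call Eq. (1) an N-system if at some $A=A_b$ there are $\eta_s$ and $\theta_-<\theta_+$ with the following three properties.

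**(N1)** $q(\theta_-+u,\eta_s,A_b)=W'(u)$. The function $W$ vanishes and has nondegenerate minima at $0$ and $u_+=\theta_+-\theta_-$, and is positive between them.

**(N2)** At $(\theta_-,\eta_s,A_b)$ one has $Q=0$, $Q_\eta>0$ and $q_\eta Q_\theta<0$.

Then $C=Q_\eta-q_\eta Q_\theta/q_\theta>0$ at that point, which therefore continues to a homogeneous state $(\theta_h(A),\eta_h(A))$. Put $Q_+=Q(\theta_+,\eta_s,A_b)$.

**(N3)** At $\eta=\eta_s$, $A=A_b$,
$$
B=-Q_+\int_{\theta_-}^{\theta_+}q_\eta\,d\theta>0,\qquad J=\int_{\theta_-}^{\theta_+}(q_\eta\eta_h'+q_A)\,d\theta\ne0 .
$$

The signs are those of Ref. [3]. The condition $J\ne0$ says that varying $A$ unbalances the two phases. No variational structure is assumed.

Let $\Theta''=W'(\Theta)$ with $\Theta(-\infty)=u_+$, $\Theta(+\infty)=0$, and set
$$
Z=\int\Theta'^2dz,\qquad \delta=(\epsilon Z/B)^{1/3},\qquad \mu=\epsilon/\delta,\qquad \alpha=\tau\epsilon^2,\qquad A=A_b-\mu Zh/J .\tag{2}
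$$
Thus $\tau$ is the ratio of the inhibitor diffusivity to the activator diffusivity.

We call a traveling wave *stable* if every solution starting close to it in $H^2(\mathbb R^2)$ stays close to the set of its translates and rotations, and approaches that set exponentially.

**Theorem.** *There is a universal $\tau_0$ with the following property. For each $\tau>\tau_0$ there exist $h$, $c>0$ and a smooth ring-shaped domain $\Omega$, all independent of $q$ and $Q$, such that every planar N-system with parameters (2) and sufficiently small $\epsilon$ has a stable traveling wave. Its speed is $(c+O(\mu))/\delta$. Its hot region is $\delta\Omega$, bounded by walls of width $O(\epsilon)$. It tends to $(\theta_h,\eta_h)$ exponentially in all directions.*

### B. The interface problem

Measure length in units of $\delta$ and time in units of $\delta^2$. Write $\theta=\theta_h+u$ and $\eta=\eta_h-\delta^2Q_+\phi$. Since $\delta^2=\mu Z/B$, Eq. (1) becomes
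$$
\tau\mu^2u_t=\mu^2\Delta u-F,\qquad \phi_t=\Delta\phi+g .\tag{3}
$$
Here $F=q$ and $g=Q/Q_+$ are smooth functions of $(u,\mu\phi,\mu h)$ which vanish at $u=\phi=0$, and
$$
F=W'(u)+\mu[\phi\,p(u)+h\,p_1(u)]+O(\mu^2),\qquad g=g_0(u)+O(\mu).
$$
The scaling gives $\int_0^{u_+}p\,du=Z=-\int_0^{u_+}p_1\,du$ and $g_0(u_+)=1$.

The Green's function of $\lambda-\Delta-c\,\partial_1$ is
$$
G_\lambda(x)=\frac1{2\pi}e^{-cx_1/2}K_0(k|x|),\qquad k^2=\lambda+c^2/4 .
$$
Let $\Omega$ be smooth, bounded and symmetric under $x_2\to-x_2$. The words "even" and "odd" refer to this reflection. Let $\Sigma=\partial\Omega$ have arclength $s$, outward normal $\nu$ and curvature $\kappa=\operatorname{div}\nu$. We call $\Sigma$ a *traveling interface* of speed $c>0$ if
$$
\tau c\,\nu_1+\kappa+\phi_0=h\ \text{ on }\Sigma,\qquad \phi_0=G_0*1_\Omega .\tag{4}
$$

The linearized motion of a normal displacement $f$ and an inhibitor fluctuation $\psi$ is
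$$
\tau f_t=Df-Vf-\psi|_\Sigma,\qquad \psi_t=\Delta\psi+c\,\partial_1\psi+f\delta_\Sigma ,\tag{5}
$$
where $D=\partial_s^2+\tau c\,x_1'(s)\partial_s$ and $V=\partial_\nu\phi_0-\kappa^2$. Denote its generator, on pairs with $e^{cx_1/2}\psi$ bounded, by $\mathcal L_0$. Eliminating $\psi$ gives the dispersion relation
$$
T(\lambda)f\equiv(\tau\lambda-D+V)f+\int_\Sigma G_\lambda(\cdot-y)f(y)\,ds_y=0 .\tag{6}
$$
For $\operatorname{Re}\lambda>-c^2/4$, $T$ is an analytic Fredholm family of index zero, invertible for large positive $\lambda$. Its roots, counted by Jordan chains, are the eigenvalues of $\mathcal L_0$.

Each infinitesimal rigid motion $X$ gives a mode $(-X\cdot\nu,\,X\cdot\nabla\phi_0)$. These modes span a three-dimensional invariant space $E_0$ with eigenvalue zero. Longitudinal translation is even. Transverse translation and rotation are odd, and they form a Jordan chain because rotation turns the velocity.

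We call $\Sigma$ *nondegenerate* if the root $0$ has multiplicity exactly three. We call it *strictly stable* if, in addition, there is no other root with $\operatorname{Re}\lambda\ge0$.

### C. From interfaces to solutions

**Proposition 1.** *If $\Sigma$ is nondegenerate, then for small $\mu$ Eq. (3) has an exponentially localized traveling wave of the form (8) below, with speed $c_\mu=c+O(\mu)$.*

*Proof.* Put $c_\mu=c+\mu\gamma$, $\mathcal A=-\Delta-\tau c_\mu\partial_1$ and $\mathcal B=-\Delta-c_\mu\partial_1$. We must solve $\mu^2\mathcal Au+F=0$ and $\mathcal B\phi=g$.

Let $d$ be the signed distance to $\Sigma$, positive outside. In a fixed tube around $\Sigma$,
$$
-\mathcal A=\partial_d^2+b\,\partial_d+D_d,\qquad b=\frac{\kappa}{1+\kappa d}+\tau c_\mu\nu_1 .\tag{7}
$$
The tangential operator $D_d$ has leading part $(1+\kappa d)^{-2}\partial_s^2$. Its coefficients differ from those of $D$ by $O(|d|+\mu)$.

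Choose bounded solutions of
$$
-Y''+W''(\Theta)Y=-p(\Theta)-\Theta',\qquad -Y_1''+W''(\Theta)Y_1=-p_1(\Theta)+\Theta' .
$$
They exist because the right sides are orthogonal to $\Theta'$. They converge exponentially at $\pm\infty$, and $Y_1(+\infty)=0$. We seek
$$
u=\Theta(z)+\mu[\phi\,Y(z)+hY_1(z)]+\mu^2v,\qquad z=d/\mu-\zeta(s).\tag{8}
$$
Functions of $z$ are joined to their limits by a cutoff $\chi(d)$, which is supported in the tube and equals 1 near $\Sigma$. The resulting errors are exponentially small.

With $\langle x\rangle=(1+|x|^2)^{1/2}$ and a small fixed $\beta>0$, let
$$
\omega=e^{\beta\mu\langle x\rangle}+e^{cx_1/2+c\langle x\rangle/4}.
$$
Let $\|v\|_*$ be the $C^{1,1/2}$ norm of $\omega v$ in the stretched variable $x/\mu$. We consider even $\zeta,v$ satisfying
$$
\|\zeta\|_{W^{2,\infty}}+|\gamma|\le N_1,\qquad \int_\Sigma\zeta\nu_1=0,\qquad \|v\|_*\le N_2 .\tag{9}
$$
Below, $O_0$ marks bounds independent of $N_1,N_2$. All other error terms are uniform for fixed $N_1,N_2$.

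*The inhibitor.* Let $C_1=ZC/B$ and write its equation as
$$
(\mathcal B+\mu C_1)\phi=1_\Omega+\mathcal N,\qquad \mathcal N=g-1_\Omega+\mu C_1\phi .
$$
Outside a fixed ball the terms of order $\mu$ cancel, since $Y(+\infty)=-p(0)/W''(0)$. There $\mathcal N=O(\mu^2)(|\phi|+|v|)$, with Lipschitz constant $O(\mu^2)$ in $\phi$. Inside the ball, $\mathcal N=g_0(\Theta)-1_\Omega+O_0(\mu)+O(\mu^2)$, with Lipschitz constant $O(\mu)$.

The explicit Bessel kernel of $(\mathcal B+\mu C_1)^{-1}$ gives the following bounds for a potential and its gradient.

- A source supported in the ball, with unit $L^3$ norm, produces $O_0(1)/\omega$.
- A source bounded by $1/\omega$ produces $O(\mu^{-1})/\omega$. On bounded sets it produces only $O(1)$, because the kernel times $e^{cx_1/2+c|x|/4}$ is bounded in $L^1$.

By contraction there is a unique solution $\phi$ near $(\mathcal B+\mu C_1)^{-1}1_\Omega$, and $\omega(|\phi|+|\nabla\phi|+|\Delta\phi|)=O_0(1)$. It tends to $\phi_0$ in $C^1_{\rm loc}$.

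The source $\mu^{-1}(g_0(\Theta)-1_\Omega)$ concentrates on $\Sigma$ with density $\zeta+\text{const}$. Since the kernel is only logarithmically singular, uniformly in the tube
$$
\mu^{-1}(\phi-\phi_0)=G_0*(\zeta\delta_\Sigma)+\gamma\,\partial_c\phi_0+O_0(1)+o(1).\tag{10}
$$

*The activator.* Let $\mathcal M=\mu^2\mathcal A+W''(\Theta)$. Substituting (8) turns the activator equation into $\mathcal Mv=R$, where
$$
R=\mu^{-1}(b+\phi-h)\Theta'-\Theta'D\zeta+\zeta'^2\Theta''+\frac{O_0(1)+o(1)}{\omega}.
$$
By Eq. (4) and $\phi_0\in C^{1,1}$, we have $b+\phi_0-h=Vd+\mu\tau\gamma\nu_1+O(d^2)$. With Eq. (10), this bounds $\omega R$, for small $\mu$, in terms of $N_1$ alone.

Put $w=\chi\Theta'$, $Pv=Z^{-1}\int vw\,dz$ and $\hat PR=P[(1+\kappa d)^2R]$. Appendix A proves that
$$
\|(\mathcal M+wP)^{-1}R\|_*\le \text{const}\,\|\omega R\|_\infty,\qquad \hat P\mathcal Mv=-\mu^2(Pv)''+\mu\,\mathcal Kv,\tag{11}
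$$
where $\|\mathcal Kv\|_\infty\le\text{const}\,\sup(|v|+\mu|\nabla v|)$. It therefore suffices to solve
$$
(\mathcal M+wP)v=R,\qquad \hat PR-\mu\,\mathcal Kv=0 .\tag{12}
$$
Indeed, these equations imply $-\mu^2(Pv)''+(\hat Pw)Pv=0$. Since $\hat Pw>0$, this forces $Pv=0$.

Differentiating the equation for $\phi_0$ in $c$ shows that $\tau\nu_1+\partial_c\phi_0=T'(0)\nu_1$ on $\Sigma$. Using $d=\mu(z+\zeta)$ and $\int\Theta'\Theta''=0$, we obtain
$$
\hat PR-\mu\,\mathcal Kv=\mathcal T(\zeta,\gamma)+O_0(1)+o(1),\qquad \mathcal T(\zeta,\gamma)=T(0)\zeta+\gamma\,T'(0)\nu_1 .
$$
The root $0$ is simple in the even class. Hence $\mathcal T$ is an isomorphism from the pairs $(\zeta,\gamma)$ with $\zeta\perp\nu_1$ onto the even functions in $L^\infty(\Sigma)$.

Consider the map
$$
(\zeta,\gamma)\mapsto(\zeta,\gamma)-\mathcal T^{-1}(\hat PR-\mu\,\mathcal Kv),\qquad v\mapsto(\mathcal M+wP)^{-1}R .
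$$
It preserves the set (9) if we choose first $N_1$ large, then $N_2$ large, then $\mu$ small. That set is convex and compact in the $C^1$ topology. The map is continuous there, since $\zeta''$ enters linearly and converges weak-$*$ along convergent sequences. Schauder's theorem gives a solution of Eq. (12). By elliptic regularity, $u$ and $\phi$ are smooth and decay exponentially with all derivatives. ∎

## III. General method for deciding stability

**Proposition 2.** *Consider the waves of Proposition 1 as $\mu\to0$.*

*(a) Their eigenvalues in $\operatorname{Re}\lambda\ge0$ stay bounded and accumulate only at roots of Eq. (6).*

*(b) Every root with $\operatorname{Re}\lambda>0$ is a limit of eigenvalues.*

*(c) If $\Sigma$ is strictly stable, the waves are stable for small $\mu$.*

Write a fluctuation of $(u,\phi)$ as $(v,\mu\psi)$, and let $\mathcal L_\mu$ be the linearized operator in the moving frame. For $\Psi=(v,\psi)$, the equation $(\lambda-\mathcal L_\mu)\Psi=\hat\Psi$ reads
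$$
\mu^2(\tau\lambda+\mathcal A)v+F_uv+\mu F_\phi\psi=\tau\mu^2\hat v,\tag{13}
$$
$$
(\lambda+\mathcal B)\psi-\mu^{-1}g_uv-g_\phi\psi=\hat\psi .\tag{14}
$$
Here $F_\phi$ and $g_\phi$ are $O(\mu)$. Fix $\varkappa>0$ with $4\varkappa^2\le\min\{W''(0),W''(u_+)\}$, put $\rho=e^{c_\mu x_1/2}$, and use the norm
$$
\|\Psi\|=\sup\rho\left(\frac{|v|}{e^{-\varkappa|d|/\mu}+\mu^{3/2}}+|\psi|\right).
$$

### A. The weight does not affect the unstable spectrum

Fix a small $\mu$ and let $\operatorname{Re}\lambda\ge0$. Let $\mathcal L_\infty$ be the linearization at the homogeneous state. Up to a constant, the symbol of $\lambda-\mathcal L_\infty$ has determinant
$$
[\mu^2(\tau\lambda+\xi\cdot\xi-i\tau c_\mu\xi_1)+q_\theta]\,[\lambda+\xi\cdot\xi-ic_\mu\xi_1+\delta^2Q_\eta]-\delta^2q_\eta Q_\theta .
$$
For $\xi_2$ real and $0\le\operatorname{Im}\xi_1\le c_\mu/2$, both brackets have positive real part. Their product is then not a negative number, so by (N2) the determinant does not vanish. Thus $\lambda-\mathcal L_\infty$ is inverted by a kernel integrable against $1+\rho$.

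Split $\mathcal L_\mu-\mathcal L_\infty=V_1+V_2$, with $V_1$ compactly supported and $V_2$ uniformly small. The same Neumann series inverts $\lambda-\mathcal L_\infty-V_2$ on $L^2$, on the weighted space, and on their intersection. Hence $\lambda-\mathcal L_\mu$ is Fredholm of index zero in both spaces. Its eigenfunctions satisfy $\Psi=(\lambda-\mathcal L_\infty-V_2)^{-1}V_1\Psi$, so they lie in the intersection. By induction, so do its Jordan chains.

### B. The limit of the fluctuations

Write $\Psi_\mu\rightsquigarrow(f,\psi)$ if $\|\Psi_\mu\|$ is bounded, $v_\mu+f(s)\Theta'(z)\to0$ uniformly in the tube, and $\psi_\mu\to\psi$ locally uniformly.

**Lemma.** *Along a sequence $\mu\to0$, let $(\lambda_\mu-\mathcal L_\mu)\Psi_\mu=\hat\Psi_\mu$, with $\operatorname{Re}\lambda_\mu\ge0$ and both norms bounded.*

*(i) If $\lambda_\mu\to\lambda$ and $\hat\Psi_\mu\rightsquigarrow\hat\Psi$, then along a subsequence $\Psi_\mu\rightsquigarrow\Psi$, where $(\lambda-\mathcal L_0)\Psi=\hat\Psi$.*

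*(ii) If $\|\hat\Psi_\mu\|\to0$, and either $\Psi_\mu\rightsquigarrow0$ or $|\lambda_\mu|\to\infty$, then $\|\Psi_\mu\|\to0$.*

*Proof. Step 1: away from the walls.* For a fixed large $N$ we have $F_u\ge2\varkappa^2$ when $|d|\ge N\mu$. Kato's inequality and the maximum principle, applied to Eq. (13), give
$$
\rho|v|\le\text{const}\Big(e^{-\varkappa|d|/\mu}\sup_{|d|\le N\mu}|v|+\mu^2\Big).\tag{15}
$$

*Step 2: across the walls.* If $\mu^2|\lambda_\mu|\to\infty$, the resolvent bound for the Laplacian gives $\rho v\to0$ uniformly. Otherwise, stretch by $1/\mu$ around any sequence of points of $\Sigma$. Every limit is a bounded solution of $(\sigma-\Delta+W''(\Theta))v=0$ with $\operatorname{Re}\sigma\ge0$. By Appendix A it is a constant multiple of $\Theta'$.

Define
$$
w_*=\mu\chi\,\partial_du,\qquad \Phi(s)=-\frac1Z\int \frac{v\,w_*\,e^{\tau c_\mu x_1}}{1+\kappa d}\,dz,\qquad f_\mu=e^{-\tau c_\mu x_1(s)}\Phi .
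$$
By Eq. (8), $w_*=\Theta'+O(\mu e^{-\varkappa|z|}+\mu^2)$. Together with Eq. (15), this shows that $v+f_\mu\Theta'\to0$ uniformly in the tube.

*Step 3: along the walls.* We first need second derivatives of $u$. Mollifying $\zeta$ on the scale $\mu$ changes the remainder in Eq. (8) by $O(\mu^2)$. All stretched derivatives of $u$ and $\phi$ are bounded, by elliptic regularity. Interpolation then shows that the first two stretched derivatives of the remainder, and of $\mu\phi$, are $O(\mu^{3/2})$. Therefore
$$
\partial_sw_*=-\zeta'\Theta''+o(1),\qquad \mu\,\partial_s^2u=o(1),
$$
and $\mu\,\partial_d^2u=o(1)$ on the support of $\chi'$.

Differentiating $\mu^2\mathcal Au+F=0$ in $d$ gives the exact identity
$$
(\mu^2\mathcal A+F_u)\partial_du=\mu^2[(\partial_db)\,\partial_du+(\partial_dD_d)u]-F_\phi\,\partial_d\phi .
$$
Hence $U=\mu^{-2}(\mu^2\mathcal A+F_u)w_*$ is bounded, and for bounded $z$
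$$
U=-\kappa^2\Theta'-p(\Theta)\,\partial_\nu\phi_0+o(1).
$$

The operator $\mathcal A$ is symmetric for the measure $e^{\tau c_\mu x_1}dx$. Testing Eq. (13) with $\xi(s)w_*$, for smooth $\xi$, gives
$$
\iint\Big\{v\Big[\tau\lambda_\mu\xi w_*-w_*D_d\xi-\frac{2\xi'\partial_sw_*}{(1+\kappa d)^2}+\xi U\Big]+\xi w_*\Big[\frac{F_\phi}{\mu}\psi-\tau\hat v\Big]\Big\}e^{\tau c_\mu x_1}(1+\kappa d)\,dz\,ds=0 .\tag{16}
$$
In the sense of distributions, this has the form
$$
\tau\lambda_\mu\Phi-\Phi''=a_0+a_1'+\lambda_\mu a_2,\qquad a_0,a_1=O(1),\quad a_2=O(\mu).
$$
If $|\lambda_\mu|\to\infty$, the one-dimensional Green's function gives $\Phi=O(|\lambda_\mu|^{-1/2}+\mu)$. If $\lambda_\mu$ is bounded, $\Phi$ is uniformly Lipschitz, so $f_\mu\to f$ uniformly along a subsequence.

*Step 4: the inhibitor.* After conjugation by $\rho$, the inverse of $\lambda_\mu+\mathcal B$ has a kernel bounded by $K_0(c_\mu|x|/2)/2\pi$.

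In case (ii), Steps 2 and 3 give $v\to0$ uniformly in the tube. Equations (15) and (14) then give $\|\Psi_\mu\|\to0$.

In case (i), the source $\mu^{-1}g_uv$ concentrates to $f\delta_\Sigma$, because $\int g_0'(\Theta)\Theta'dz=-1$. Thus $\psi_\mu$ converges locally uniformly to $\psi=G_\lambda*(f\delta_\Sigma+\hat\psi)$. Pass to the limit in Eq. (16), using $\int\Theta'\Theta''=0$ and $\int p(\Theta)\Theta'=-Z$. The result is the weak form of $(\tau\lambda-D+V)f+\psi=\tau\hat f$. ∎

### C. Proof of Proposition 2

Part (a) follows by applying the Lemma to normalized eigenfunctions.

For (b), surround a root $\lambda_0$ by a small circle free of roots. By the Lemma, the resolvents are uniformly bounded on it. Suppose that, along a sequence, there is no eigenvalue inside. The maximum modulus principle then bounds the resolvents at $\lambda_0$ as well. Applying (i) to $\hat\Psi_\mu=(-\hat fw,0)$ shows that the range of $T(\lambda_0)$ contains every smooth $\hat f$. This is impossible for an operator of index zero with a kernel.

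For (c), let $E_\mu$ be the span of the three modes $(\mu X\cdot\nabla u,\,X\cdot\nabla\phi)$. The weight $\omega$ makes their norms bounded. They converge in the sense $\rightsquigarrow$ to the corresponding basis of $E_0$.

Suppose that the spectral subspace for $\operatorname{Re}\lambda\ge0$ is larger than $E_\mu$ along a sequence. An eigenvector in the quotient gives $\Psi_\mu$ with
$$
\|\Psi_\mu\|=\operatorname{dist}(\Psi_\mu,E_\mu)=1,\qquad (\lambda_\mu-\mathcal L_\mu)\Psi_\mu=\hat\Psi_\mu\in E_\mu .
$$
By (a), $\lambda_\mu$ is bounded. The coordinates of $\hat\Psi_\mu$ are bounded too. Otherwise we could divide by their size, and (i) would equate a nonzero element of $E_0$ to zero.

So along a subsequence $\Psi_\mu\rightsquigarrow\Psi$, with $(\lambda-\mathcal L_0)\Psi\in E_0$. Strict stability forces $\Psi\in E_0$. Subtract from $\Psi_\mu$ the element of $E_\mu$ with the same coordinates as $\Psi$. By (ii), the difference tends to zero in norm. This contradicts $\operatorname{dist}(\Psi_\mu,E_\mu)=1$.

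Now fix a small $\mu$. The operator $\mathcal L_\mu$ is sectorial, so its semigroup decays exponentially in $H^2$ modulo $E_\mu$. Choose a time $t_0$ at which it contracts by the factor $1/4$ modulo $E_\mu$.

The semiflow of Eq. (3) is smooth in $H^2$, and $E_\mu$ is the tangent space to the smooth orbit of the wave under rigid motions. Data at a small distance $r$ from the orbit are therefore at distance at most $r/4+O(r^2)\le r/2$ at time $t_0$. Rigid motions act isometrically and commute with the flow, so this estimate can be iterated. ∎

## IV. Slowly traveling autosolitons

As $c\to0$,
$$
2\pi G_0(x)=\ell-\log|x|+O(c\ell),\qquad \ell=\log(4/c)-\gamma_E ,
$$
on bounded sets, where $\gamma_E$ is Euler's constant. We therefore start from a disc or annulus $\Omega_*$ satisfying
$$
\kappa+\phi_*=\text{const on }\partial\Omega_*,\qquad \phi_*=-\frac1{2\pi}\log|\cdot|*1_{\Omega_*}.\tag{17}
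$$
The linearization of this equation is
$$
Hf=-f''+(\partial_\nu\phi_*-\kappa^2)f-\frac1{2\pi}\int\log|\cdot-y|\,f(y)\,ds_y .
$$
We call $\Omega_*$ *stable at fixed area* if $\langle f,Hf\rangle>0$ for all nonzero $f$ orthogonal to $1,\nu_1,\nu_2$. Such a set belongs to a smooth family of radial solutions parametrized by the area $a$. Let $M(a)=\int\nu_1^2\,ds$, which is half the perimeter, and put
$$
n=\frac{d\log M}{d\log a}.
$$

**Proposition 3.** *Let $\Omega_*$ be stable at fixed area. For small $c>0$ there is a traveling interface of the same area, within $O(c\ell)$ of $\partial\Omega_*$. Its parameters depend continuously on $c$, and*
$$
\tau=\frac{a^2\ell}{4\pi M}+O(1),\qquad h=\frac{a\ell}{2\pi}+O(1).\tag{18}
$$
*If $n>1$, this interface is strictly stable. If $n<1$, it is nondegenerate and Eq. (6) has a positive root.*

### A. Existence

Describe $\Sigma$ as an even normal graph $f\in C^{2,1/2}$ over $\partial\Omega_*$. Prescribe its area and put its centroid at the origin. Treat $j=\tau c$ and $h'=h-a\ell/2\pi$ as unknowns. Equation (4) then differs from $j\nu_1+\kappa+\phi_*=h'$ by a term which is $O(c\ell)$ together with its derivative in $f$.

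At $c=0$ the linearization is
$$
(f,j,h')\mapsto\Big(Hf+j\nu_1-h',\ \int f,\ \int fx_1\Big).
$$
It has index zero. For an element of its kernel, pairing with $\nu_1$ gives $j=0$. Pairing with $f$ then gives $f\in\mathbb R\nu_1$, and the last constraint gives $f=0$.

The implicit function theorem now provides a solution which is continuous in $c$ and $C^1$ in $a$. It lies within $O(c\ell)$ of the static family, and its $a$-derivative converges to that of the static family. The usual bootstrap in Eq. (4) makes $\Sigma$ smooth.

Multiply Eq. (4) by $\nu_1$ and integrate. This gives $\tau c\int\nu_1^2=-\iint_{\Omega\times\Omega}\partial_1G_0(x-y)$. Only the part of $G_0$ that is odd in $x_1$ contributes. With $r=|x-y|$, we obtain
$$
\tau\int_\Sigma\nu_1^2=\frac1{4\pi}\iint_{\Omega\times\Omega}\Big[\ell-\log r-\frac{(x_1-y_1)^2}{r^2}+O(c^2\ell)\Big]dx\,dy .\tag{19}
$$
The error is a kernel independent of $\Omega$. So Eq. (18) holds and may be differentiated in $a$ at fixed $c$, which gives
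$$
\frac{\partial_a\tau}{\partial_ah}=\frac{a(2-n)}{2M}+o(1).\tag{20}
$$

### B. All dangerous roots are small

Conjugation gives
$$
\tilde T(\lambda)=e^{cx_1/2}\,T(\lambda)\,e^{-cx_1/2}=\tau\lambda+\mathcal H+S_k .
$$
Here $S_k$ has the symmetric kernel $K_0(kr)/2\pi$. The operator $\mathcal H$ is real and independent of $\lambda$. It equals $-\partial_s^2+V$ plus a first-order operator whose coefficients are $O(c\ell)$ in $C^1$.

Let $\tilde T(\lambda)f=0$, with $\|f\|_{L^2}=1$ and $\operatorname{Re}\lambda\ge0$, and pair this equation with $f$. The Fourier representation of $K_0$ shows that $\operatorname{Re}\langle f,S_kf\rangle\ge0$. So the real part of the pairing bounds $\tau\operatorname{Re}\lambda$, $\|f\|_{H^1}$ and $\operatorname{Re}\langle f,S_kf\rangle$. Since $\operatorname{Im}K_0$ is bounded in the sector $|\arg k|\le\pi/4$, the imaginary part bounds $\tau\operatorname{Im}\lambda$.

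Thus $k\to0$ as $c\to0$, and we may use
$$
K_0(kr)=(\ell_k-\log r)\Big(1+\frac{k^2r^2}4\Big)+\frac{k^2r^2}4+\cdots,\tag{21}
$$
where
$$
\ell_k=\log(2/k)-\gamma_E=\ell-\tfrac12L,\qquad L=\log(1+\Lambda),\qquad \Lambda=4\lambda/c^2 .
$$
After identifying $\Sigma$ with $\partial\Omega_*$, this yields
$$
\langle f,\tilde T(\lambda)f\rangle=\tau\lambda\|f\|^2_{L^2}+\langle f,Hf\rangle+\frac{\ell_k}{2\pi}\Big|\int f\Big|^2+o(1)\|f\|_{H^1}^2 .\tag{22}
$$
Here $\ell_*=\operatorname{Re}\ell_k\to\infty$, while $\operatorname{Im}\ell_k$ is bounded. Hence $\int f\to0$, and so $\liminf\langle f,Hf\rangle\ge0$. The real and imaginary parts of Eq. (22) now give $\tau\lambda\to0$.

It therefore suffices to work in a region
$$
\{\operatorname{Re}\lambda\ge0,\ |\lambda|\ell\le\varepsilon_c\}\cup\{|\Lambda|\le\tfrac12\},\tag{23}
$$
where $\varepsilon_c\to0$ and $\varepsilon_c\ge1/\ell$. All estimates below are uniform in this region.

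### C. Reduction to two scalar equations

The vectors $e_i=e^{cx_1/2}\nu_i$ are annihilated by $\tilde T(0)$. We treat the even class ($i=1$) and the odd class ($i=2$) separately. For $f\perp e_i$ in the given class, Eq. (22) and stability at fixed area imply
$$
\operatorname{Re}\langle f,\tilde T(\lambda)f\rangle\ge c_0\Big(\|f\|_{H^1}^2+\ell_*\Big|\int f\Big|^2\Big),\qquad c_0>0 .\tag{24}
$$
The adjoint of $\tilde T(0)$ has a real null vector $e_i^*$ in each class. By Eq. (24) we can normalize it so that $e_i^*-e_i\perp e_i$. Since $(\mathcal H^\dagger-\mathcal H)e_i=O(c\ell)$, the same estimate gives $e_i^*=\nu_i+O(c\ell)$ in $L^2$.

The means of $e_2$ and $e_2^*$ vanish by parity. The divergence theorem gives $\int e_1=ca/2+o(c)$.

To find the mean of $e_1^*$, differentiate Eq. (4) in $a$ at fixed $c$. If $\dot f$ is the resulting normal displacement, then
$$
T(0)\dot f+c\,\nu_1\,\partial_a\tau=\partial_ah .
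$$
Multiply by $e^{cx_1/2}$ and pair with $e_1^*$. The first term drops out, leaving
$$
c\,(M+o(1))\,\partial_a\tau=\Big(\int e_1^*+\frac{ca}2+o(c)\Big)\partial_ah .
$$
By Eq. (20),
$$
\int e_1^*=\frac{ca}2(1-n)+o(c).\tag{25}
$$
This small mean couples the speed to the area, and it decides stability.

Let $\mathcal E=\tilde T(\lambda)-\tilde T(0)$. By Eq. (21), $\mathcal E$ is $\tau\lambda$ plus the integral operator with kernel
$$
-\frac L{4\pi}+\frac{\lambda r^2}{8\pi}\Big[\ell+1-\log r-\frac12\Big(1+\frac1\Lambda\Big)L\Big]+o(|\lambda|).\tag{26}
$$
The error has this size because the $\lambda$-derivative of the terms omitted in Eq. (21) is $O(|k|^2\ell)=o(1)$. Apart from the constant kernel $-L/4\pi$, the operator $\mathcal E$ has norm $O(|\lambda|\ell)$.

By Eq. (24) there is a unique $f_i\perp e_i$, analytic in $\lambda$, for which $\tilde T(\lambda)(e_i+f_i)$ is a multiple of $e_i$. It satisfies
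$$
\|f_i\|_{H^1}+\ell_*^{1/2}\Big|\int f_i\Big|=O\big(c|L|\ell_*^{-1/2}+|\lambda|\ell\big).
$$
The roots of Eq. (6), with their multiplicities, are the zeros of the Schur complement
$$
d_i(\lambda)=\langle e_i^*,\mathcal E(e_i+f_i)\rangle .
$$

Since $\int e_i^*=O(c)$, the contribution of $f_i$ to $d_i/\lambda$ is
$$
O\Big(\frac{|L|^2}{|\Lambda|\ell_*}+|\lambda|\ell^2\Big)=o(1+|L|).
$$
For the first term we used $|L|^2=O(|\Lambda|)$. The second term is $o(1)$ when $|\lambda|\le\ell^{-3}$. Otherwise $|L|\ge\ell$, while $|\lambda|\ell^2=o(\ell)$.

It remains to evaluate $\langle e_i^*,\mathcal Ee_i\rangle/\lambda$. By Eq. (25), the constant kernel contributes
$$
\frac{a^2}{8\pi}\,2(n-1)\frac L\Lambda+o(1).
$$
In the other terms we may replace $e_i,e_i^*$ by $\nu_i$ and $\Omega$ by $\Omega_*$, at a cost $O(c\ell^2)$. For a kernel $\mathcal G$,
$$
\iint\nu_i(x)\nu_i(y)\,\mathcal G(x-y)\,ds_x\,ds_y=-\iint_{\Omega_*\times\Omega_*}\partial_i^2\mathcal G(x-y)\,dx\,dy .
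$$
Those terms therefore give
$$
\tau M-\frac1{4\pi}\iint\Big[\ell+\frac12-\log r-\frac{(x_i-y_i)^2}{r^2}-\frac12\Big(1+\frac1\Lambda\Big)L\Big]dx\,dy+o(1).
$$
By Eq. (19) and radial symmetry, the large and the shape-dependent parts cancel. We arrive at
$$
\frac{d_i(\lambda)}\lambda=\frac{a^2}{8\pi}\,\mathcal D_i(\Lambda)+o(1+|L|),\tag{27}
$$
with the universal functions
$$
\mathcal D_2=\Big(1+\frac1\Lambda\Big)\log(1+\Lambda)-1,\qquad \mathcal D_1=\mathcal D_2+2(n-1)\frac{\log(1+\Lambda)}\Lambda .\tag{28}
$$

### D. The zeros

We have
$$
\mathcal D_2=\int_0^1\log(1+y\Lambda)\,dy,\qquad \frac L\Lambda=\int_0^1\frac{dy}{1+y\Lambda}.
$$
For $\operatorname{Re}\Lambda\ge0$ the second integral has positive real part. So does the first, unless $\Lambda=0$. At infinity, $\mathcal D_i=L+O(1)$.

In the odd class, Eq. (27) therefore excludes zeros in the region (23) with $|\Lambda|\ge1/2$. In the disc $|\Lambda|\le1/2$, the function $\mathcal D_2=\Lambda/2-\Lambda^2/6+\cdots$ has one simple zero. By Rouché's theorem, $d_2$ has exactly two zeros there. The translation-rotation chain places both at the origin.

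In the even class with $n>1$, the ratio $|\mathcal D_1|/(1+|L|)$ is bounded below for $\operatorname{Re}\Lambda\ge0$. Hence $d_1$ has only the simple zero at the origin in that half-plane. The interface is strictly stable.

If $n<1$, then $\mathcal D_1(0)=2(n-1)<0$, while $\mathcal D_1\to+\infty$ along the positive axis. The zero of $d_1$ at the origin is still simple. Since $d_1/\lambda$ is real and changes sign, there is also a positive root. This proves Proposition 3. ∎

## V. Discs and rings

A disc of radius $\mathcal R$ solves Eq. (17). On the angular mode $m\ge1$, the operator $H$ has the eigenvalue
$$
\frac{m^2-1}{\mathcal R^2}-\frac{\mathcal R}2\Big(1-\frac1m\Big).
$$
The disc is thus stable at fixed area for $\mathcal R^3<12$, which is the threshold of Ref. [3]. However, $n=1/2$, so $\mathcal D_1=\log(1+\Lambda)-1$. Slowly traveling discs have the unstable root
$$
\lambda=(e-1+o(1))\,c^2/4 .\tag{29}
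$$
By Propositions 1 and 2, they give linearly unstable waves in every N-system.

Now take an annulus with outer radius $\mathcal R$ and inner radius $\sigma\mathcal R$, and put $t=1-\sigma^2$. The potential $\phi_*$ is constant in the hole. In the annulus its radial derivative is $-(|x|^2-\sigma^2\mathcal R^2)/2|x|$. The curvatures of the two walls are $1/\mathcal R$ and $-1/\sigma\mathcal R$. Equation (17) becomes
$$
\frac1{\mathcal R^3}=\frac{\sigma\,[\,t+(1-t)\log(1-t)\,]}{4(1+\sigma)}=\frac{t^2}{16}\,(1+O(t)).\tag{30}
$$
Hence $a=\pi\mathcal R^2t\propto t^{-1/3}$ and $M=\pi\mathcal R(1+\sigma)\propto t^{-2/3}$, up to analytic factors $1+O(t)$. It follows that
$$
n=2+O(t).\tag{31}
$$

We now check stability at fixed area for small $t$. Take $f=(y_1/\sigma\mathcal R)\cos m\vartheta$ on the inner wall and $f=(y_2/\mathcal R)\cos m\vartheta$ on the outer wall. The sine modes behave identically. For $m\ge1$,
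$$
\frac{2m}\pi\langle f,Hf\rangle=\Big(1+\frac{\beta_m}{\sigma^3}\Big)y_1^2+2\sigma^my_1y_2+(1+\beta_m-mt)\,y_2^2,\qquad \beta_m=\frac{2m(m^2-1)}{\mathcal R^3}.
$$

For $m=1$ the form equals $(y_1+\sigma y_2)^2$. It vanishes only on translations.

For $m\ge2$, Eq. (30) gives $\beta_m\ge m^3t^2/12$. Thus $1+\beta_m-mt\ge1-\frac43\sqrt t$, uniformly in $m$. Also $\sigma^{2m}=(1-t)^m\le1-mt+\frac12m(m-1)t^2$. The determinant of the form is therefore at least
$$
\Big(2-\frac43\sqrt t\Big)\beta_m-\frac{m(m-1)t^2}2=m(m-1)t^2\Big[\frac{m+1}4\big(1-O(\sqrt t)\big)-\frac12\Big]>0 .
$$

For $m=0$, the area constraint gives $y_2=-y_1$, and
$$
\frac{\langle f,Hf\rangle}{2\pi y_1^2}=-\frac12\log(1-t)-\frac t2-\frac{1+\sigma^{-3}}{\mathcal R^3}=\frac{t^2}8+O(t^3)>0 .
$$
So every sufficiently thin annulus (30) is stable at fixed area and has $n>1$.

*Proof of the Theorem.* Fix one such annulus. Proposition 3 gives a strictly stable traveling interface for every small $c>0$. By Eq. (18), $\tau(c)$ is continuous and tends to infinity as $c\to0$, so it takes every value above some $\tau_0$. None of this involves $q$ or $Q$. For each such $\tau$, Propositions 1 and 2(c) give a stable traveling wave of Eq. (3) for all small $\mu$. Undoing the scaling (2) completes the proof. ∎

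## VI. Conclusion

We have shown that the universal stability theory of N-systems extends to moving planar patterns, and that in this setting it can be proved for the original equations. The nonlinearities enter the limiting shape and speed only through the length $(\epsilon Z/B)^{1/3}$. A slow pattern built on a radial shape that is stable at fixed area is stable if $n>1$ and unstable if $n<1$.

The criterion has a simple interpretation. A faster pattern leaves more of its inhibitor behind, so at fixed $A$ its area $a\approx2\pi h/\ell$ grows with its speed. By Eq. (18), steady motion requires $\tau\approx h\times\text{area}/\text{perimeter}$. For a disc this ratio increases with the area, so a gain in speed reinforces itself. A thin ring becomes wider in radius and thinner as its area grows. Its friction increases faster than its driving force, and the speed returns to its steady value.

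For this reason the slow discs produced by the drift instability are not stable in the regime treated here, in contrast with the formal conclusion of Ref. [11]. Stable motion is nevertheless possible with two components.

We have not estimated $\tau_0$ or the admissible range of $\epsilon$. By Eq. (18), $c=\exp(-4\pi M\tau/a^2+O(1))$, and $\epsilon$ is taken small after $c$ is fixed. The required $\epsilon$ may therefore be very small. Fast simply connected spots and three-dimensional patterns are not covered.

## Appendix A: The layer operator

Let $\Pi$ be the orthogonal projection on $\Theta'$ in $L^2(dz)$. Suppose that $v(y,z)$ is bounded and
$$
(\sigma-\Delta+W''(\Theta)+\iota\,\Pi)\,v=0,\qquad \operatorname{Re}\sigma\ge0,\quad\iota\in\{0,1\}.
$$
We claim that $v$ is a constant multiple of $\Theta'$, and that $v=0$ unless $\sigma=\iota=0$.

By the maximum principle, $v$ decays exponentially in $z$. The coefficient of $\Theta'$ is a bounded solution of $f''=(\sigma+\iota)f$. It is therefore constant, and it vanishes unless $\sigma+\iota=0$. On the complement of $\Theta'$, the operator $-\partial_z^2+W''(\Theta)$ is bounded below by some $\lambda_1>0$. So the bounded function $I(y)=\int|v-\Pi v|^2dz$ satisfies $I''\ge2\lambda_1I$, and hence vanishes. This proves the claim.

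Next we prove the first part of Eq. (11). Conjugation by $\omega$ changes the stretched operator by terms that vanish as $\mu\to0$. If the bound on $\sup\omega|v|$ failed, we could normalize and stretch around points where the supremum is nearly attained. The limit would be a nonzero bounded null function of $-\Delta+W''(\Theta)+\Pi$, or of $-\Delta$ plus a positive constant. Neither exists.

Local elliptic estimates upgrade this bound to the norm $\|\cdot\|_*$. The operator $\mathcal M+wP$ is a relatively compact perturbation of the invertible operator $\mu^2\mathcal A+W''(0)$, so it is onto.

For the second part of Eq. (11), Eq. (7) gives
$$
(1+\kappa d)^2\mathcal Mv=-\mu^2\partial_s^2v+(1+\kappa d)^2(-\partial_z^2+W''(\Theta))v+O(\mu^2|\nabla v|).
$$
Apply $P$. Commuting $P$ with $\mu^2\partial_s^2$ costs $O(\mu^2)\sup(|v|+|\nabla v|)$, since $\zeta$ is bounded in $W^{2,\infty}$. In the second term, integrate by parts twice. The result is $O(\mu)\sup|v|$, because $-\partial_z^2+W''(\Theta)$ annihilates $\Theta'$. The sum of these errors defines $\mu\,\mathcal Kv$.

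## Appendix B: The cubic model

Take the FitzHugh-Nagumo nonlinearities $q=\theta^3-\theta-\eta$ and $Q=\theta+\eta-A$, which were used in Ref. [3]. Conditions (N1)–(N3) hold with
$$
\theta_\pm=\pm1,\quad\eta_s=0,\quad A_b=-1,\quad B=4,\quad C=\tfrac32,\quad Z=\tfrac{2\sqrt2}3,\quad J=-\tfrac43 .
$$
For every $\tau>\tau_0$ and all small $\epsilon$, this system has a stable traveling ring at
$$
\alpha=\tau\epsilon^2,\qquad A=-1+(3/2)^{1/3}\,h\,\epsilon^{2/3}.
$$
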